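\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
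\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Modularity in mixed signature]{Modularity of elliptic curves over non-CM quadratic extensions of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a quadratic extension of a totally real field, and suppose that $K$ has a real place. We show that every elliptic curve over $K$ is modular.
\end{abstract}

\maketitle

\section{Introduction}

An elliptic curve $E$ over a number field $K$ is called modular if $L(E,s)=L(\pi,s-\frac12)$ for an automorphic representation $\pi$ of $\GL_2(\A_K)$ of weight zero and trivial central character, the Euler factors agreeing place by place. For totally real $K$, such a $\pi$ is a Hilbert eigenform of parallel weight $2$. The theorem of Wiles \cite{Wi}, Taylor--Wiles \cite{TW} and Breuil--Conrad--Diamond--Taylor \cite{BCDT} is the case $K=\Q$ of the following conjecture.

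\begin{Conj}\label{conj}
Every elliptic curve over a number field $K$ is modular.
\end{Conj}

Yoshikawa \cite{Yo} proved this for abelian totally real fields unramified at $3$, $5$ and $7$. Totally real fields of small degree are treated in \cite{FLS,DNS,Box}. Over CM fields there are the results of Allen--Khare--Thorne \cite{AKT} and Caraiani--Newton \cite{CN}, and the imaginary quadratic case was recently completed in \cite{OAI}. For a quadratic extension of a totally real field of arbitrary signature, Boxer--Calegari--Gee--Pilloni \cite{BCGP1} proved that elliptic curves are \emph{potentially} modular. We know of no field with both real and complex places for which Conjecture \ref{conj} has been established. Our main result is the following.

\begin{Thm}\label{main}
Let $K$ be a number field which has a real place and has degree at most $2$ over a totally real subfield. Then every elliptic curve over $K$ is modular.
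\end{Thm}

Thus the field in \cite{Yo} need not be abelian, unramified at $3,5,7$, or totally real. Theorem \ref{main} applies, for example, to $\Q(\sqrt[4]{2})$ and to every field generated by a Salem number. Over these fields it shows that $L(E,s)$, which is meromorphic by \cite{BCGP1}, is entire.

\begin{Rem}
The quadratic extensions that we leave out are the CM fields. We use the endoscopic classification of Mok \cite{Mok} and, through \cite{BCGP1}, that of Arthur. Our theorem therefore has the same dependence on the twisted weighted fundamental lemma as \cite{BCGP1}. We also use results from the preprints \cite{AHTW,BCGP2,OAI,RC,Su}, which are stated where they are needed.
\end{Rem}

We now outline the proof. If $K/F$ is quadratic, then $\Ind_K^FH^1(E)$ has repeated Hodge--Tate weights, and our main task is to prove a lifting theorem in these weights which allows $p$ to be small and ramified in $F$.

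Let $F\neq\Q$ be totally real, $M_0$ an imaginary quadratic field, $M=FM_0$, and $c$ the complex conjugation of $M$. Let $G=\Res_{F/\Q}\mathrm U(2,2)$ be the quasi-split unitary group. On its toroidally compactified Shimura varieties, let $\cL$ be the automorphic line bundle whose square is the log canonical bundle. For a prime $p$ split in $M_0$, fix $\bar\Q_p\simeq\mathbb C$, and let $\eps$ be the cyclotomic character. We call a continuous representation $r:G_M\to\GL_4(\bar\Q_p)$ \emph{suitable} if:
\begin{enumerate}
\item $r^c\simeq r^\vee\eps^{-3}$ with sign $+1$, and $\bar r$ is irreducible;
\item $r$ ramifies at finitely many places, all split over $F$, and is pure of weight $3$ at almost all places;
\item at each $v|p$, $r$ is Hodge--Tate and upper triangular, with diagonal characters $\psi_{v,1},\dots,\psi_{v,4}$ equal to $\eps^{-1},\eps^{-1},\eps^{-2},\eps^{-2}$ on an open subgroup of inertia.
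\end{enumerate}
We use the following terms for a suitable $r$.
\begin{itemize}
\item It is \emph{distinguished} if for each $v|p$ the four $\psi_{v,i}$ are distinct.
\item It is \emph{large} if no open subgroup has abelian image, and the following holds whenever $r\simeq\Ind_L^Ms$ with $[L:M]=2$: $c$ extends to an involution of $L$ such that $s^c\simeq s^\vee\eps^{-3}$, and the logarithms of the units $u$ of $L$ with $uu^c=1$ span a $\Q_p$-subspace of $L\otimes\Q_p$ of dimension at least $2$.
\item It is \emph{classical} if there is an automorphic representation $\pi$ of $G$ contributing to the coherent cohomology of $\cL$, whose base change $\pi_M$ satisfies
\[
\mathrm{rec}(\pi_{M,v}|\det|^{-3/2})^{\rm ss}\simeq(r|_{W_{M_v}})^{\rm ss}
\]
for almost all $v$, including all $v\nmid p$ which are split over $F$.
\item It is \emph{strongly classical} if moreover, at each $v|p$, there are characters $\alpha,\beta$ of order at most $2$ such that $(\psi_{v,i})_i=(\alpha\eps^{-1},\beta\eps^{-1},\beta\eps^{-2},\alpha\eps^{-2})$ and $\pi_{M,v}$ has supercuspidal support $\{\alpha|\cdot|^{\pm1/2},\beta|\cdot|^{\pm1/2}\}$.
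\end{itemize}

The first step is a classicality theorem. It is proved in Section \ref{pfclass}, after some algebraic preparation in Section \ref{lie}.

\begin{Prop}\label{class}
Let $r$ be suitable.
\begin{enumerate}
\item If $r$ is distinguished and large, and occurs in the ordinary completed cohomology of $G$, then $r$ is classical.
\item If $r$ is strongly classical, then it occurs in the ordinary completed cohomology of $G$.
\end{enumerate}
\end{Prop}

The idea of detecting classicality by the Sen operator is due to Pan \cite{Pan}, and it was extended to $\mathrm{GSp}_4/\Q$ in \cite{BCGP2}. In place of the Cousin complex and the multiplicity one theorem of \cite{BCGP2}, we use Lie algebra cohomology twisted by the Cartan $3$-form.

The second step, in Section \ref{pflift}, combines Proposition \ref{class} with lifting theorems in regular weight. The Taylor--Wiles condition (TW) is defined there. We write $A_5(b)\subset S_5(b)\subset\mathrm{Sp}_4(\F_2)$ for the subgroups fixing an odd theta characteristic; they are absolutely irreducible.

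\begin{Thm}\label{lift}
Let $r$ be suitable, distinguished and large. Then $r$ is classical in each of the following cases:
\begin{enumerate}
\item $p>2$, $\bar r$ satisfies {\rm(TW)}, and $\bar r$ has a suitable strongly classical lift;
\item $p=2$, $\bar r(G_M)\supset A_5(b)$, and $\bar r$ extends to a homomorphism $G_F\to S_5(b)$ taking every complex conjugation to a double transposition.
\end{enumerate}
\end{Thm}

The last step, in Section \ref{pfmain}, joins $E$ by five congruences to an abelian surface over a totally real field to which (2) applies. Three of them come from the cyclic covers of \cite{OAI}, which follow an idea of Darmon \cite{Dar}. The other two are the $3$--$5$ switch of Wiles and the $2$--$3$ switch of \cite{BCGP2}.

\section{Lie algebra computations}\label{lie}

We use the following notation.
\begin{enumerate}
\item $C=\mathbb C_p$, and $\g=\bigoplus_{\tau\in\Sigma}\mathfrak{gl}_4(C)$ for a finite set $\Sigma$. The diagonal and upper triangular subalgebras are $\mathfrak t\subset\mathfrak b$, the Weyl group is $W$, and $Z(\g)$ is the center of $U(\g)$.
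\item $\lambda=(-1,0,0,1)_\tau$. Thus $\lambda+\rho=(\frac12,\frac12,-\frac12,-\frac12)_\tau$ is dominant, and its stabilizer $W_\lambda$ is generated by commuting simple reflections.
\item $\Lambda$ is the completion of $\mathrm{Sym}(\mathfrak t)$ at $0$, with maximal ideal $\m_\Lambda$.
\item $\cO_0$ and $\cO_\lambda$ are the blocks of $0$ and $\lambda$ in category $\cO$ deformed over $\Lambda$. Objects are finitely generated $U(\g)\otimes\Lambda$-modules, and $h\in\mathfrak t$ acts on the $\mu$-component by $\mu(h)+h\in\Lambda$. The deformed Verma modules are $\Delta(\mu)$.
\item $V=\bigotimes_\tau\mathfrak{sl}_4$. The translation functor $\theta:\cO_\lambda\to\cO_0$ is a direct summand of $V\otimes-$, and $\theta^*$ is its adjoint.
\end{enumerate}

We recall some standard facts \cite{Jan,Soe}. The simple module $L(w\cdot0)$ is killed by $\theta^*$ if and only if $ws>w$ for some simple reflection $s\in W_\lambda$. Otherwise its projective cover is the image under $\theta$ of a projective. The functor $\theta^*\theta$ is a direct sum of copies of the identity. Put
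\[
P=\theta\Delta(\lambda),\qquad A=\End(P)=\Lambda\otimes_{\Lambda^{W_\lambda}}\Lambda .
\]
The local ring $A$ is generated by $\Lambda$ and $Z(\g)$.

\subsection*{Twisted cohomology}
Let $\omega(X,Y,Z)=\sum_\tau\tr([X_\tau,Y_\tau]Z_\tau)$. For a $\g$-module $N$, let $H_\omega(N)$ be the $\Z/2$-graded cohomology of the cochain complex $C^*(\g,N)$ with differential $d+\omega\wedge$.

\begin{Lem}\label{acyclic}
If $N\in\cO_0$ is simple and $\theta^*N=0$, then $H_\omega(N)=0$. If $\nabla$ is the undeformed dual Verma module of weight $0$, then $H_\omega(\nabla)\ne0$.
\end{Lem}

\begin{proof}
Write $N=L(w\cdot 0)$ with $ws>w$. By Beilinson--Bernstein localization, $N=R\Gamma(\mathcal M)$ for a $D$-module $\mathcal M$ on the variety of parabolic subalgebras $\mathfrak p$ of type $s$. It suffices to show that the complex of sheaves $(\wedge^*\g^\vee\otimes\mathcal M,d+\omega)$ is acyclic. Filter it by the powers of the ideal generated by the subbundle $(\g/\mathfrak p)^\vee$. The bundle of stabilizers acts by zero on $\mathcal M$. Hence each graded piece is the tensor product of $\mathcal M$ with a complex of homogeneous vector bundles, whose fiber is the twisted complex of $\mathfrak p$ with coefficients in $\wedge^j(\g/\mathfrak p)^\vee$. Filter this fiber in the same way for $\mathfrak{sl}_2\subset\mathfrak p$. We obtain twisted complexes of $\mathfrak{sl}_2$ with finite-dimensional coefficients $N'$. They are acyclic, since $H^*(\mathfrak{sl}_2,N')=(N')^{\mathfrak{sl}_2}\otimes(C\oplus C\omega)$.

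Only cochains of weight zero contribute to $H_\omega(\nabla)$, and they are the same as for the module coinduced from the trivial character of the opposite Borel subalgebra $\mathfrak b^-$. As $\omega|_{\mathfrak b^-}=0$, Shapiro's lemma gives $H_\omega(\nabla)=H^*(\mathfrak b^-,C)\neq0$.
\end{proof}

\subsection*{A periodic complex}
For $N\in\cO_0$ of finite length, the part of $C^i(\g,N)$ of generalized weight zero is finite-dimensional and exact in $N$. So it equals $\Hom(Q_i,N)$ for a projective $Q_i\in\cO_0$. The operators $d$ and $\omega$ give maps $Q_i\to Q_{i-1}$ and $Q_i\to Q_{i-3}$. The other generalized weight spaces are acyclic, so $(Q,d)$ computes $H^*(\g,N)$. By \cite{CM}, Ext groups between objects of finite length are the same as in the category of all $\g$-modules. Therefore $(Q,d)$ is a resolution of the trivial module $C$.

Let $\cK$ be the $2$-periodic complex $(Q,d+\omega)$. Then $\Hom(\cK,N)$ computes $H_\omega(N)$.

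\begin{Prop}\label{periodic}
The complex $\cK$ is homotopy equivalent to a periodic complex $\cK'$ with a subcomplex $P\otimes_A\mathcal D$, such that:
\begin{enumerate}
\item $\mathcal D$ is a periodic complex of finite free $A$-modules, and $\mathcal D\otimes_AC$ is not acyclic;
\item each term of the quotient has a finite filtration by modules $\theta\Delta(\mu)$ with $\mu\in W\cdot\lambda$ and $\mu\neq\lambda$.
\end{enumerate}
\end{Prop}

\begin{proof}
Split off contractible summands to obtain a minimal complex $\cK'$. The projective cover of a simple $N$ appears $\dim H_\omega(N)$ times in a period. By Lemma \ref{acyclic}, each term is $\theta P'$ with $P'\in\cO_\lambda$ projective. Since $\Delta(\lambda)$ is projective, a Verma flag of $P'$ can be chosen to start with a direct sum of copies of $\Delta(\lambda)$ and to contain no further copy. For $\mu\neq\lambda$ we have $\Hom(P,\theta\Delta(\mu))=0$ by adjunction. So the resulting sums of copies of $P$ form a subcomplex $P\otimes_A\mathcal D$ satisfying (2).

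The module $\theta^*\nabla$ is the dual Verma module of weight $\lambda$. Thus $\Hom(P,\nabla)=C$, and $\Ext^*(\theta\Delta(\mu),\nabla)=0$ for $\mu\ne\lambda$. Hence $\Hom_A(\mathcal D,C)$ computes $H_\omega(\nabla)\neq0$.
\end{proof}

\section{Proof of Proposition \ref{class}}\label{pfclass}

Let $r$ be suitable. We add the following notation.
\begin{enumerate}
\item $\Sigma$ is the set of the $d=[F:\Q]$ embeddings of $M$ extending a fixed embedding of $M_0$. Thus $G(\Q_p)=\prod_v\GL_4(M_v)$, over the places induced by $\Sigma$, and $\g=\mathrm{Lie}\,G_C$. Let $B=TU$ be the upper triangular subgroup of $G(\Q_p)$, and $U_0\subset U$ the subgroup of integral matrices.
\item $S$ is a finite set of primes containing $p$ and those at which $M$ or $r$ ramifies. The tame level $J$ is neat, and hyperspecial outside $S$. The Shimura varieties $\Sh_{JJ_p}$ have dimension $4d$.
\item Let $v$ be a place of $M$, either outside $S$, or split over $F$ and prime to $p$. For $w\in W_{M_v}$, let $t_w$ be the element of the spherical Hecke algebra or of the Bernstein center which acts on $\pi$ by the trace of $w$ on $\mathrm{rec}(\pi_{M,v}|\det|^{-3/2})$.
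\item $O$ is the ring of integers of a large finite extension of $\Q_p$, $\m$ is the maximal ideal of the spherical Hecke algebra attached to $\bar r$, and $\Pi=\widetilde H^{4d}(J,O)_\m[1/p]$. We write $\widetilde H^{j,\la}$ for the locally analytic vectors of $\widetilde H^j(J,O)\widehat\otimes_OC$.
\item $\delta(t)=\prod_{v,i}(\psi_{v,i}\eps^{i-1})(\mathrm{Art}\,t_{v,i})$, where uniformizers correspond to geometric Frobenius elements. This is a unitary character of $T$ with derivative $\lambda$. Let $x$ be the system of eigenvalues given by $\delta$ and by $t_w\mapsto\tr r(w)$.
\end{enumerate}
The group $T$ acts on the ordinary part $\Ord\Pi\subset\Pi^{U_0}$ \cite{Em2}, a contracting $t$ acting by $h_t=\sum_{u\in U_0/tU_0t^{-1}}ut$. We say that $r$ \emph{occurs} if, for some $S$ and $J$, the generalized $x$-eigenspace $\cW$ of $\Ord\Pi$ is nonzero. Its dual $H$ is a finite module over the completed local ring of weight space at $x$. We denote this ring by $\Lambda$, and keep the same letters after extending scalars to $C$. Let $\TT\subset\End_\Lambda(H)$ be the local $\Lambda$-algebra generated by the $t_w$ and by $T$.

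Let $C_x$ be the line on which the $t_w$ act by $x$, $U$ acts trivially, and $T$ acts by the smooth character $\delta_B\delta\lambda^{-1}$, where $\delta_B$ is the modulus character. A module with commuting actions of the $t_w$ and of the abstract group $B$ is \emph{negligible} if $C_x$ is not a subquotient of it. Negligible modules are stable under subquotients, extensions and filtered colimits. A complex is negligible if its cohomology is.

We let $B$ act on the objects of finite length of $\cO_0$ and $\cO_\lambda$ as follows. The group $U$ acts by exponentiation. After choosing a branch $\log:T\to\mathfrak t$, we let $t\in T$ act on the $\mu$-component by $\mu(t)\exp(\log t)\in\Lambda$. All morphisms are then $B$-equivariant.

\subsection*{The ordinary family}
We use the following quantitative form of the vanishing theorem of Caraiani--Scholze \cite{CS}.

\begin{Thm}[\cite{AHTW}]\label{vanish}
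Let $\ell\notin S$ split completely in $M$. There is a spherical Hecke operator $D$ at $\ell$ which kills $H^i_c(\Sh_{JJ_p},O/p^m)$ for all $i>4d$, all $J_p$ and all $m$, and which is nonzero on every Satake parameter having no two eigenvalues in the ratio $\ell$ at any place above $\ell$.
\end{Thm}

By purity, we can choose $\ell$ so that $D$ and its dual are nonzero at $x$. We replace $D$ by their product.

\begin{Lem}\label{ext}
Let $\mu\in W\cdot\lambda$, and let $Z$ be a $\Lambda$-module of finite length. Then $\Ext^i_\g(\Delta(\mu)\otimes_\Lambda Z,\widetilde H^{j,\la})$ is negligible unless $(\mu,i,j)=(\lambda,0,4d)$. In that case it maps canonically onto $\Hom_\Lambda(Z,\cW)$, with negligible kernel.
\end{Lem}

\begin{proof}
The summands at maximal ideals other than $\m$ give negligible modules. As $\bar r$ is irreducible, the boundary cohomology vanishes at $\m$ (see \cite{CS}). By Theorem \ref{vanish}, Poincar\'e duality and Hochschild--Serre, a fixed power of $D$ kills $H^j(\Sh_{JJ_p},Y)_\m$ for $j\neq4d$ and every finite $O[J_p]$-module $Y$. Hence a power of $D$ kills $\widetilde H^j_\m$ for $j\ne 4d$, and also kills $\Ext^1_{O[[J_p]]}(\widetilde H_{4d,\m},Y)$ for every finitely generated $Y$. Take for $Y$ the kernel of a free cover. We see that a power of $D$ on $\Pi$ factors $J_p$-equivariantly through a finite sum of spaces of continuous functions on $J_p$. Locally analytic functions, twisted by a character, have no higher $\mathfrak b$-cohomology by the Poincar\'e lemma. Since $x(D)\neq0$, this settles the cases $j\neq4d$ and $i>0$.

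In the remaining cases the module is a smooth representation of $B$. On such representations the functor of $U$-coinvariants is exact, and is obtained from the $U_0$-invariants by inverting $h_t$ for a strictly contracting $t$. On each isotypic part for the maximal compact subgroup of $T$, the operator $h_t$ acts compactly at each radius of analyticity \cite[\S4.2]{Em1}. By Riesz theory, the coinvariants are the direct sum of a negligible module and the generalized $C_x$-eigenspace. On the vectors of $\Pi^{U_0}$ corresponding to the latter, $h_t$ has generalized eigenvalue $\delta(t)(\mu-\lambda)(t)$. If $\mu\ne\lambda$, then $\lambda-\mu$ is a nonzero sum of positive roots, so this eigenvalue has absolute value $>1$. This is impossible, because $\Pi$ is unitary. If $\mu=\lambda$, the eigenvalue is a unit, and the eigenspace is $\Hom_\Lambda(Z,\cW)$ by \cite{So2}.
\end{proof}

Let $a_{\tau,i}\in\Lambda$ be the coordinates of the universal weight plus $\rho$. They reduce to $\lambda+\rho$.

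\begin{Lem}\label{family}
Suppose that $r$ occurs. Then $H$ is free over $\Lambda$, the ring $\TT$ is reduced, and $r$ deforms to a polarized representation $r_\TT$ over $\TT$ with traces $t_w$. Moreover, $\bar r$ comes from an ordinary, regular algebraic, conjugate self-dual cuspidal representation of $\GL_4(\A_M)$. If $r$ is distinguished, then $r_\TT$ is upper triangular at $v|p$, and its $i$-th diagonal character has $\tau$-Sen weight $a_{\tau,i}-\frac32$.
\end{Lem}

\begin{proof}
By Lemma \ref{ext}, $\Hom_\Lambda(-,\cW)$ is exact, so $H$ is free. The ordinary Hecke algebra is finite over the Iwasawa algebra, so each of its components through $x$ covers a component of weight space. The points of regular dominant weight with $D\neq0$ are Zariski dense on these components. At such a point, ordinary vectors are locally algebraic by the slope argument above, and come from cohomology at finite level because $D\neq0$. That cohomology is cuspidal, and the Hecke operators act semisimply on its ordinary part. Hence $\TT$ is reduced.

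The base changes of these points are ordinary, and cuspidal because $\bar r$ is irreducible. Their Galois representations interpolate to $r_\TT$. By density, $r_\TT$ has a flag with the stated characters at each minimal prime. If the characters are distinct at $x$, then idempotents in the image of $\TT[G_{M_v}]$ separate them, and the flag is defined over $\TT$.
\end{proof}

\subsection*{The Galois action}
Let $\widetilde M$ be the Galois closure of $M$, and let $r_\tau$ $(\tau\in\Sigma)$ be the conjugates of $r_\TT|_{G_{\widetilde M}}$. Let $R$ be $\bigotimes_\tau\wedge^2r_\tau$, twisted by the character which makes the following Eichler--Shimura relation hold:
\begin{equation}\label{ES}
\text{each $g\in G_{\widetilde M}$, acting on $H$, is killed by its characteristic polynomial on $R$.}
\end{equation}
For Frobenius elements at completely split primes, this is the congruence relation of \cite{Wed}. (It is stated there for the similitude group. It passes to $G$, which has the same connected Shimura varieties, by the reciprocity law on components.) The general case follows by continuity.

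\begin{Lem}\label{typic}
If $r$ occurs and is distinguished and large, then $H\simeq R\otimes_\TT H'$ for a $\TT$-module $H'$, equivariantly for an open subgroup of $G_{\widetilde M}$.
\end{Lem}

\begin{proof}
(i) Let $\fq$ be a prime of $\TT$ with $\fq\cap\Lambda$ of height at most $1$. We claim that the Zariski closure $\mathcal G$ of the image of $(r_\tau\bmod\fq)_\tau$ contains $\prod_\tau\SL_4$.

An inertia group at $p$ acts triangularly. A multiplicative relation among its $4d$ diagonal characters gives a linear relation among the $a_{\tau,i}-\frac32$ modulo $\fq$, and there cannot be two independent ones. So $\mathcal G$ has rank at least $4d-1>3d$. The projections of $\mathcal G^\circ$ to the factors are isomorphic to each other, and reductive since $r$ is irreducible. Thus they have rank $4$, and are Levi subgroups with blocks of equal size. If they are $\GL_4$, the claim follows from Goursat's lemma and the bound on the rank. They are not tori, since $r$ is large.

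Suppose that they are $\GL_2\times\GL_2$. Then $r_\TT\bmod\fq\simeq\Ind_L^Ms$ for a quadratic extension $L$, and this specializes to $r$. We have $s^c\simeq s^\vee\eps^{-3}$ for the involution $c$ in the definition of largeness, since this holds at $x$, where $s$ and its conjugate over $M$ are distinct. For an embedding $\sigma$ of $L$, let $y_\sigma$ be the $\sigma$-Sen weight of $\det s$ minus its value at $x$, so that $y_{\sigma c}=-y_\sigma$. Up to constants, the two $y_\sigma$ above $\tau\in\Sigma$ are the sums of two complementary pairs of the $a_{\tau,i}$. For each unit $u$ with $uu^c=1$, class field theory gives
\[
\sum_{\sigma|_M\in\Sigma}y_\sigma\log\sigma(u)=0\quad\text{in }\TT/\fq .
\]
By largeness, $\fq\cap\Lambda$ then contains two independent linear forms. This contradiction proves the claim.

(ii) Let $\fq$ be minimal. We argue as in \cite{Nek}. Let $\mathcal H$ be the identity component of the Zariski closure of the Galois image on $H_\fq\oplus R_\fq$. The relation \eqref{ES} holds on $\mathcal H$, so every weight of $H_\fq$ is a weight of $R_\fq$. By (i), $R_\fq$ is irreducible and minuscule. Hence all constituents of $H_\fq$ are isomorphic to $R_\fq$. If the unipotent radical of $\mathcal H$ were nontrivial, its Lie algebra would embed, as a module for a Levi subgroup, in a sum of copies of $\End(R_\fq)$. It would then have a zero weight, giving a unipotent $u\neq1$ which centralizes a maximal torus. For $t$ in that torus with distinct eigenvalues on $R_\fq$, the element $tu$ violates \eqref{ES}. So there is an open subgroup $\Gamma\subset G_{\widetilde M}$ on which $H_\fq$ is a sum of copies of $R_\fq$, for all minimal $\fq$.

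(iii) As $H$ is torsion-free, $\TT[\Gamma]$ acts on it through its image in $\End_\TT(R)$. By (i) and the lemmas of Burnside and Nakayama, this image is all of $\End_\TT(R)$ after localizing at any prime of $\Lambda$ of height $1$. The free module $H$ is the intersection of its localizations at these primes. Hence the matrix algebra $\End_\TT(R)$ acts on $H$, and the lemma follows.
\end{proof}

\subsection*{Locally analytic functions}
Let $\cF$ be the sheaf of locally analytic functions on the toroidal compactification over $C$ of infinite level at $p$. To have an action of $G(\A_f)$, we pass to the limit over tame levels and cone decompositions, and we take $J$-invariants in all cohomology groups. Through the Hodge--Tate period map, $\cF$ is an algebra over the structure sheaf of $\mathrm{Fl}=\prod_\tau\mathrm{Gr}(2,4)$. Let $\fl\oplus\n$ be the stabilizer of a point of $\mathrm{Fl}$, with $\fl=\bigoplus_\tau(\mathfrak{gl}_2\times\mathfrak{gl}_2)$ and $\n=\bigoplus_\tau\n_\tau$. We use the same letter for an algebraic representation of the stabilizer and for its homogeneous bundle.

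\begin{Thm}[\cite{RC}; see also \cite{Pan} and {\cite[\S\S3--4]{BCGP2}}]\label{sen}\leavevmode
\begin{enumerate}
\item $H^j(\cF)=\widetilde H^{j,\la}$.
\item The bundle $\n$ kills $\cF$. Thus $Z(\fl)$ acts on $\cF$, commuting with $\g$ and $G(\A_f)$, and $Z(\g)$ acts through the Harish-Chandra map $Z(\g)\to Z(\fl)$.
\item The Sen operator of $\widetilde H^{j,\la}$ is, up to sign, the element of $Z(\fl)$ given by the Hodge cocharacter.
\item For a homogeneous bundle $\mathcal V$ on which $\n$ acts trivially, restriction to $\n$ identifies the $i$-th cohomology sheaf of $C^*(\g,\mathcal V\otimes\cF)$ with $(\wedge^i\n^\vee\otimes\mathcal V\otimes\cF)^\g$. This is the sheaf of sections of finite level of the automorphic bundle attached to $\wedge^i\n^\vee\otimes\mathcal V$.
\end{enumerate}
\end{Thm}

Part (4) expresses that $C^*(\g,\cF)$ computes the pro-Kummer-\'etale cohomology of the completed structure sheaf, and that the geometric Sen operator is given by the Kodaira--Spencer isomorphism between $\n^\vee$ and $\Omega^1(\log)$.

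We write characters of $Z(\fl)$ as $(a,b\,|\,a',b')_\tau$, normalized so that restriction to $Z(\g)$ forgets the bar. If $\n_\tau$ has highest weight $(1,0\,|\,0,-1)$, then $Z(\fl)$ acts on the homogeneous bundle of highest weight $\nu$ by $\nu+(-\frac12,-\frac32\,|\,\frac32,\frac12)_\tau$. Put
\[
\kappa=(\tfrac12,-\tfrac12\,|\,\tfrac12,-\tfrac12)_\tau,\qquad
\kappa'=(\tfrac32,-\tfrac12\,|\,\tfrac12,-\tfrac32)_\tau,\qquad
\cN=\textstyle\bigotimes_\tau\n_\tau\subset V.
\]
The algebra $Z(\fl)$ acts on $\cN\otimes\cF$ in two commuting ways: through $\cF$, and diagonally. Let $Y$ be the localization of $R\Gamma(\cN\otimes\cF)$ at $\kappa$ for the first action and at $\kappa'$ for the second. A truncated Godement resolution makes $Y$ a bounded complex carrying all the actions. For $N\in\cO_0$, set
\[
\Psi(N)=\varinjlim_kC^*\bigl(\g,\Hom_C(N/\m_\Lambda^kN,Y)\bigr).
\]
By Artin--Rees, $\Psi$ is an exact functor to uniformly bounded complexes with an action of $B\times G(\A_f^p)$. We apply it to periodic complexes by totalization.

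\begin{Lem}\label{psi}\leavevmode
\begin{enumerate}
\item $H^i\Psi(C)$ is the coherent cohomology $H^{i-3d}(\cL)$, in the limit over $J_p$.
\item For $N\in\cO_\lambda$ we have $H^i\Psi(\theta N)=\varinjlim_k\Ext^i_\g(N/\m_\Lambda^kN,R\Gamma(\cF))_\kappa$. The action of $Z(\g)$ on $\theta N$ induces operators lying in the completion of $Z(\fl)$ at $\kappa$.
\item $\Psi(\cK)$ is negligible if and only if $\Psi(C)$ is.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) A $\g$-invariant section of $\wedge^i\n^\vee\otimes\cN\otimes\cF$ is an equivariant map $\wedge^i\n\to\cN\otimes\cF$, or equivalently $\wedge^i\n\otimes\cN^\vee\to\cF$. So the second action is read off from $\wedge^i\n$, and the first from $\wedge^i\n\otimes\cN^\vee$. The only constituent of $\wedge^*\n$ with character $\kappa'$ is $\bigotimes_\tau\wedge^3\n_\tau$. Its product with $\cN^\vee$ has exactly one constituent with character $\kappa$, the line of weight $(1,1\,|\,{-1},-1)_\tau$. The dual of this line gives $\cL$.

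(2) We may assume that $N$ has finite length. The other blocks of $V\otimes N$ have no Ext groups with $Y$, so $\Psi(\theta N)=R\Hom_\g(N,V^\vee\otimes Y)$. We show that the evaluation map $V^\vee\otimes\cN\otimes\cF\to\cF$ gives the isomorphism. Both sides depend only on the derived $\kappa$-torsion of $\cF$. Passing to its cohomology sheaves, we may assume that $\cF$ has generalized character $\kappa$. Let $\cF'$ be the $\kappa'$-summand of $\cN\otimes\cF$.

Filter $V^\vee$ by homogeneous subbundles with $\n$-trivial graded pieces. By Kostant's theorem \cite[\S2]{BG}, the characters of $Z(\fl)$ on the graded pieces of $V^\vee\otimes\cF'$ are of the form $\kappa'+\nu$, with $\nu$ a weight of the piece. Only those in $W(\lambda+\rho)$ contribute. This forces $\nu=(-1,0,0,1)_\tau$, which occurs only in the quotient $\cN^\vee$. Since $\kappa$ and $\kappa'$ are regular for $\fl$, translation between them is an equivalence \cite[\S4]{BG}. Hence $(\cN^\vee\otimes\cF')_\kappa\to\cF$ is an isomorphism.

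By \cite[\S2]{BG} again, the two actions of $Z(\fl)$ on $\cN\otimes\cF$ factor through the reduced union of the correspondences $z\mapsto z+\nu$, for $\nu$ a weight of $\cN$. Formally near $(\kappa,\kappa')$, this union is the graph of an isomorphism. As $Z(\g)$ acts on $Y$ through the second action, the last assertion follows.

(3) Filtering $\cK$ so that $d$ is the leading term, we get an equivariant spectral sequence from $H^*\Psi(C)$, repeated periodically, to $H^*\Psi(\cK)$. It suffices to show that it degenerates, and for this we may forget the group actions. The natural maps $U(\g)\otimes\wedge^i\g\to Q_i$ commute with $d$ and $\omega$. They identify our spectral sequence with that of $(C^*(\g,Y),d+\omega)$, which is a localization of the one for $\mathcal E=R\Gamma(C^*(\g,\cN\otimes\cF))$.

By the Thom--Sullivan construction, $\mathcal E$ is a module over a commutative differential graded algebra representing $R\Gamma(C^*(\g,\cF))$. The cohomology of this algebra is $\varinjlim H^*(\Sh_{JJ_p},\Q_p)\otimes C$, and the class of $\omega$ in it comes from $H^3(J_p,\Q_p)\otimes C$ for small $J_p$. The image of $H^3(J_p,\Q_p)$ in $H^3(\Sh_{JJ_p},\Q_p)$ is Galois invariant, because the tower is defined over $M_0$. It is therefore zero, since $H^3$ of a smooth variety has weights $\geq3$. So $\omega=d\eta$ in the algebra, and multiplication by $\exp(\eta)$ is a filtered isomorphism from $(\mathcal E,d+\omega)$ to $(\mathcal E,d)$.
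\end{proof}

By Theorem \ref{sen}, $Z(\fl)$ acts on $\cW$ and on $H$. By Lemmas \ref{ext} and \ref{psi}(2), modulo negligible modules the only cohomology of $\Psi(P)$ is $\cW_\kappa$. The ring $A$ acts on it through the algebra generated by $\Lambda$ and $Z(\fl)$.

\begin{Lem}\label{summand}
If $r$ occurs and is distinguished and large, then the residue field $C$ is a direct summand of the $A$-module $H_\kappa/\m_\Lambda H_\kappa$.
\end{Lem}

\begin{proof}
Let $\Theta_\tau$ be the Sen operator of $r_\tau$. By Lemma \ref{family}, it is triangular with eigenvalues $a_{\tau,i}-\frac32$. It splits into two blocks of rank $2$, for $i\in\{1,2\}$ and for $i\in\{3,4\}$, of the form
\[
\Theta_{\tau,j}=\begin{pmatrix}*&b_{\tau,j}\\0&*\end{pmatrix}\qquad(j=1,2).
\]
The two diagonal entries lie in $\Lambda$ and are congruent modulo $\m_\Lambda$. Since $r$ is Hodge--Tate, $b_{\tau,j}$ lies in the maximal ideal of $\TT$.

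The algebra $Z(\g)$ acts on $H$ with parameter $(a_{\tau,i})$. So over the fraction field of $\Lambda$, the algebra $Z(\fl)$ acts semisimply, through characters indexed by tuples $I=(I_\tau)$ of $2$-element subsets of $\{1,2,3,4\}$. Put $a_I=\sum_\tau\sum_{i\in I_\tau}a_{\tau,i}$; these elements are distinct. By Theorem \ref{sen}(3), the Sen operator acts on the $I$-eigenspace by $\pm a_I$ plus a constant. By Lemma \ref{typic}, its eigenspaces are also the joint eigenspaces of the $\Theta_\tau$ on $R\otimes H'$. These are all nonzero, and the one indexed by $I'$ has eigenvalue $a_{I'}$ plus a term independent of $I'$. Comparing the two sets of eigenvalues, we find that either $I'=I$ always, or $I'$ is always the complement of $I$.

It follows that $H_\kappa$ is the tensor product of $H'$ with the $2d$ blocks, and that $Z(\fl)$ acts on it through the $\Lambda$-algebra generated by the $\Theta_{\tau,j}$. Hence
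\[
H_\kappa/\m_\Lambda H_\kappa=(H'/\m_\Lambda H')\otimes\textstyle\bigotimes_{\tau,j}(Ce_1\oplus Ce_2),
\]
and $A$ acts through the algebra generated by the nilpotent operators $b_{\tau,j}\otimes n_{\tau,j}$. Here $n_{\tau,j}$ sends $e_2\mapsto e_1\mapsto0$ in one factor. Choose a nonzero $h\in H'/\m_\Lambda H'$ killed by the maximal ideal of $\TT$. The vector $h\otimes e_2\otimes\dots\otimes e_2$ is killed by all these operators and is not in the sum of their images. So it spans a direct summand.
\end{proof}

We can now prove Proposition \ref{class}. By Lemmas \ref{ext} and \ref{psi}(2), $\Psi(\theta\Delta(\mu))$ is negligible for $\mu\ne\lambda$. No nonzero subquotient of $\cW_\kappa$ is negligible. Thus Proposition \ref{periodic} and Lemma \ref{psi} give
\begin{equation}\label{key}
H^*(\cL)\text{ is negligible}\iff\mathcal D\otimes_AH_\kappa\text{ is acyclic}.
\end{equation}

By \cite{Su}, the irreducible constituents of $H^*(\cL)$ come from automorphic representations $\pi$ of $G$ with infinitesimal character $\lambda+\rho$. By \cite{Mok}, applied to the cuspidal support, $\pi$ has an isobaric base change $\pi_M$. If $\pi$ matches $r$ at almost all places, then by purity the cuspidal constituents of $\pi_M$ are unitary. So at split places $\pi$ agrees with $\pi_M$ and is generic.

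(1) Suppose that $\mathcal D\otimes_AH_\kappa$ is acyclic. Its terms are free over the regular ring $\Lambda$, so it stays acyclic modulo $\m_\Lambda$. By Lemma \ref{summand}, $\mathcal D\otimes_AC$ is then acyclic, contrary to Proposition \ref{periodic}. Hence $H^*(\cL)$ is not negligible. It therefore has a constituent on which each $t_w$ acts by $\tr r(w)$, and $r$ is classical.

(2) Choose $S$ and $J$ so that the given $\pi$ has $J$-invariants and matches $r$ outside $S$. At $v|p$, genericity shows that $\pi_v$ is induced from $\mathrm{St}(\alpha)\otimes\mathrm{St}(\beta)$. Its $U$-coinvariants have the constituent
\[
\delta_B^{1/2}\cdot(\alpha|\cdot|^{1/2},\beta|\cdot|^{1/2},\beta|\cdot|^{-1/2},\alpha|\cdot|^{-1/2})
=\delta_B\cdot(\alpha|\cdot|^{-1},\beta,\beta,\alpha|\cdot|),
\]
which is the $v$-component of $\delta_B\delta\lambda^{-1}$. So $H^*(\cL)$ is not negligible, and $H\neq0$ by \eqref{key}. \hfill$\Box$

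\section{Proof of Theorem \ref{lift}}\label{pflift}

The polarization makes $\ad\bar r$ a $G_F$-module, as in \cite{CHT}. For $p>2$, condition (TW) means:
\begin{enumerate}
\item[(a)] $\zeta_p\notin M$, and the semisimple elements of $\bar r(G_{M(\zeta_p)})$ span the matrix algebra;
\item[(b)] $H^1(\Gal(M(\bar r,\zeta_{p^m})/F),\ad\bar r(1))=0$ for all $m\geq1$.
\end{enumerate}

Fix a finite set of places split in $M/F$, containing those at which $r$ ramifies. Consider polarized deformations of $\bar r$ unramified outside this set, together with a stable flag at each $v|p$. Let $R^{\rm ord}$ be the ordinary deformation ring. It is the scheme-theoretic image of the generic fiber of this space when we forget the flags but retain their diagonal characters. We need the following lifting theorems in regular weight.

\begin{Thm}[\cite{Th1,Th2}, {\cite[Theorem 5.7.14]{BCGP2}}]\label{regular}
Suppose that $\bar r$ is as in Theorem \ref{lift}(2), or that $p>2$ and $\bar r$ satisfies {\rm(TW)} and comes from an ordinary, regular algebraic, conjugate self-dual cuspidal representation. Then $R^{\rm ord}$ is finite over the Iwasawa algebra of weight space. Its $\bar\Q_p$-points of sufficiently regular dominant weight come from ordinary, regular algebraic, conjugate self-dual cuspidal representations.
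\end{Thm}

Let us explain how this statement is obtained from the references. Its conclusions descend through solvable extensions over which $\bar r$ stays irreducible.

For $p>2$ it is proved in \cite[\S\S8--10]{Th1}, as corrected in \cite[\S7]{Th2}, when $\zeta_p\notin M$ and $\bar r(G_{M(\zeta_p)})$ is adequate. Adequacy is used there only to find Taylor--Wiles primes \cite[Proposition 4.4]{Th1}, and only through its consequences (a) and (b). Indeed, by (b) a nonzero dual Selmer class remains nonzero on the Galois group of $M(\bar r,\zeta_{p^m})$. By (a), its values there pair nontrivially, under the trace form, with an eigenprojector of a semisimple element of $\bar r(G_{M(\zeta_{p^m})})$. Chebotarev's theorem then gives the prime.

For $p=2$, the hypotheses of \cite[Theorem 5.7.14]{BCGP2} are checked as in \cite[\S8]{BCGP2}. Over a totally real extension of degree at most $2$, the image is $A_5(b)$. This group is nearly adequate, and double transpositions are strongly residually odd. Moreover, $\bar r$ is then the symmetric cube of a representation with image $\SL_2(\F_4)$. Up to twist, the latter is the reduction of a totally odd icosahedral representation, which is modular. After solvable base change, Hida theory and the symmetric cube lifting give the required ordinary cuspidal representation.

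\medskip
Now let $r$ be as in Theorem \ref{lift}. In case (1), Proposition \ref{class}(2) and Lemma \ref{family} show that $\bar r$ is ordinarily automorphic. So Theorem \ref{regular} applies in both cases. By Proposition \ref{class}(1), it remains to show that $r$ occurs.

Consider deformations in characteristic zero of $r$ with its flags. They are controlled by the mapping fiber of the map from the global cochains of $\ad r$ to the local cochains of $\ad r/\mathfrak b$ at $p$. The Euler characteristic formulas and the sign condition give $h^1-h^2=10d-6d+h^0-h^3$. By duality and purity, $h^3\le h^0(G_F,\ad r(1))=0$. So the deformation ring has dimension at least $4d$. Since $r$ is distinguished, a deformation determines its flags, and this ring is a quotient of the completed local ring of $R^{\rm ord}[1/p]$ at $r$.

Thus $r$ lies on an irreducible component $Z$ of $\operatorname{Spec}R^{\rm ord}[1/p]$ of dimension at least $4d$. Weight space has dimension $4d$, so by finiteness $Z$ covers one of its components. Hence the automorphic points $y$ of Theorem \ref{regular} are Zariski dense in $Z$. By \cite{Mok}, each descends to a cohomological cuspidal representation of $G$, with any prescribed members of the local packets.

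These descents can be taken to have a common tame level $J$. At split places the inertial type is constant on $Z$, and at inert places we take the unramified member. At a place ramified in $M/F$, the parameter is unramified over $M$, so the packet consists of constituents of an unramified principal series, which have Iwahori-fixed vectors. Therefore every such $y$ gives a system of eigenvalues on the same space $\Ord\Pi$. Any relation among the Hecke operators on $\Ord\Pi$ holds at all these $y$, hence on $Z$, hence at $x$. As the dual of $\Ord\Pi$ is finitely generated over the Iwasawa algebra with $p$ inverted, $x$ lies in its support. So $r$ occurs. \hfill$\Box$

\section{Proof of Theorem \ref{main}}\label{pfmain}

\subsection*{Descent}
We begin with the Galois representations needed to descend modularity.

\begin{Thm}[{\cite[Theorem 2.7.3]{BCGP1}}]\label{galois}
Let $K$ be a quadratic extension of a totally real field $F$, and $\pi$ a cuspidal representation of $\GL_2(\A_K)$ of weight zero and trivial central character. For each $p$ there is a $p$-adic representation of $G_K$ which matches $\pi$, up to semisimplification, at all finite places prime to $p$.
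\end{Thm}

\begin{Lem}\label{descent}
Let $K$ have degree at most $2$ over a totally real field $F$.
\begin{enumerate}
\item A cuspidal $\pi$ on $\GL_2(\A_K)$ of weight zero, with central character of finite order, has a Galois representation matching it at almost all places.
\item Let $E/K$ have no complex multiplication. Suppose that over a cyclic extension of prime degree $E$ matches a cuspidal representation of weight zero at almost all places. Then $E$ is modular.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) For $K=F$ this is well known, with compatibility at all places. Otherwise, the obstruction to extracting a square root of the central character is a $2$-torsion Brauer class of $K$, trivial at infinity. It dies over $KF'$ for all totally real quadratic extensions $F'/F$ with suitable completions at finitely many places. Over such a field, Theorem \ref{galois} applies to a twist of the base change of $\pi$. The resulting representations patch to one of $G_K$ by \cite{So1}.

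(2) The representation descends to a cuspidal $\pi$ over $K$ by \cite{AC}. By (1) and irreducibility, $H^1(E)$ matches a twist of $\pi$ at almost all places, and this twist has trivial central character. By Theorem \ref{galois}, the local parameters agree everywhere up to semisimplification. They are then equal, since one is pure and the other generic.
\end{proof}

\subsection*{Auxiliary abelian varieties}
Let $E:y^2=h(x)$ be an elliptic curve over a number field $K$, and let $n\geq3$ be odd. On the twist $h(t)y^2=h(x)$, put $R_t=(t,1)$. Let $f_t$ be the function with
\[
\mathrm{div}(f_t)=([n]R_t)-(-[n]R_t)-n(R_t)+n(-R_t),\qquad f_t(0)=1 .
\]
Let $X_t$ be the cover $z^n=f_t$. It has genus $n$, an action of $\mu_n$, and an involution $\iota$ lifting $-1$ and inverting $z$.

\begin{Thm}[{\cite[\S\S3--4]{OAI}}]\label{covers}
The $X_t$ form a smooth family over an open subset of the $t$-line, with the following properties.
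\begin{enumerate}
\item $H^1(X_t,\Z)$ is free of rank $2$ over the group ring of $\mu_n=\langle u\rangle$.
\item In a suitable basis, the geometric monodromy group contains an upper and a lower unipotent matrix with off-diagonal entries $\pm(2-u-u^{-1})$.
\item At the $x$-coordinate $t_*$ of a suitable point of $E[2n]$, the stable limit of $X_t$ is an elliptic curve isogenous to $E$ meeting a rational curve in $n$ nodes.
\end{enumerate}
\end{Thm}

Suppose that $K$ contains $\Q(\zeta_n)^+$ and has a real place. We twist $X_t$ by $\iota$ along the quadratic extension $K(\zeta_n)/K$, so that $u$ becomes defined over $K$. Each character $\xi$ of $\langle u\rangle$ then cuts out a compatible system $\rho_\xi$ of $G_K$ of rank $2$. The pairing $\langle a,\iota b\rangle$ shows that $\det\rho_\xi=\eps^{-1}$. The system $\rho_1$ comes from a quadratic twist of $E$. For $\xi\ne1$, the system $\rho_\xi$ comes from a factor of the Jacobian of $X_t/\iota$ with real multiplication, which is an elliptic curve if $\xi$ has order $3$. By (1), $\rho_\xi$ and $\rho_{\xi'}$ have the same semisimplified reduction modulo $p$ if $\xi/\xi'$ has $p$-power order.

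Let $w$ be a finite place with $t_*\in K_w$. If $t$ is $w$-adically close to $t_*$, then $X_t$ and the curve in (3) have the same reduction in the coarse moduli scheme of stable curves. So the complement of the elliptic factor in the Jacobian of $X_t$, which has dimension $n-1$, has potentially toric reduction. For $\xi\neq1$, the restriction $\rho_\xi|_{G_{K_w}}$ is then an extension of $\alpha\eps^{-1}$ by $\alpha$, where $\alpha^2=1$ and $\alpha$ is independent of $p$.

We also need the following result.

\begin{Thm}[{\cite[\S10.2]{BCGP1}}]\label{rational}
Let $B_0$ be a principally polarized abelian surface over a totally real field $F$. The moduli space of principally polarized abelian surfaces $B$, with a symplectic isomorphism $B[3]\simeq B_0[3]$ and an odd theta characteristic, is smooth and rational over $F$.
\end{Thm}

\subsection*{The Taylor--Wiles condition}
Let $K/F$ be quadratic, with $K$ of mixed signature. Let $p$ be odd, and let $\bar\rho:G_K\to\GL_2(\bar\F_p)$ have determinant $\bar\eps^{-1}$. We call $\bar\rho$ \emph{full} if the image of $G_K$ on $\Ind_K^F\bar\rho$ has a normal subgroup $\Gamma\times\Gamma$ of the following kind. For $p\geq5$, $\Gamma=\SL_2(\F_p)$. For $p=3$, $\Gamma$ is some $\SL_2(\F_{3^k})$ or the subgroup $\SL_2(\F_5)$ of $\SL_2(\F_9)$. These groups have no subgroup of index $2$, so fullness is preserved by quadratic twists.

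\begin{Lem}\label{tw}
Let $\bar r=(\Ind_K^F\bar\rho)(-1)|_{G_M}$, and suppose that $M\not\subset K(\Ind_K^F\bar\rho,\zeta_{p^\infty})$. Then {\rm(TW)} holds if $\bar\rho$ is full, or if $p\geq11$ and $\bar r|_{G_{M(\zeta_p)}}$ is irreducible.
\end{Lem}

\begin{proof}
Irreducible subgroups are adequate for $p\geq11$, by the appendix to \cite{Th1}. Let $\bar\rho$ be full. The CM field $M(\zeta_p)$ does not contain $K$. So a Sylow $2$-subgroup of $\bar r(G_{M(\zeta_p)})$ contains $Q_8\times Q_8$ and an element exchanging the two planes. It is absolutely irreducible, which gives (a). It remains to prove (b) for $p=3,5$.

Let $p=5$. Since $K$ has a real place, $-1\in\bar\eps(G_K)$. By fullness, some element of $G_{MK}$ with $\bar\eps=-1$ acts as a scalar on $\bar r$. It is central in the Galois group in (b) and acts by $-1$ on $\ad\bar r(1)$. This gives (b).

Let $p=3$. The Galois group in (b) has $\Gal(M/F)$ as a direct factor, and this factor acts by $-1$ on the complement of $\mathfrak{sp}_4$ in $\ad\bar r$. So we need only consider $\mathfrak{sp}_4(1)$, and we may restrict to $K$. There $\mathfrak{sp}_4$ is the sum of $\ad^0\bar\rho$, its conjugate, and a twist of the tensor product of $\bar\rho$ with its conjugate. It suffices that $H^0$ and $H^1$ of the normal subgroup $[\Gamma,\Gamma]^2$ vanish on these. On the tensor product, the central element $(1,-1)$ acts by $-1$. On $\ad^0$ there are no invariants. Finally, $H^1([\Gamma,\Gamma],\ad^0)=0$: this is clear for $Q_8$, holds for $\SL_2(\F_5)$ because $\ad^0$ is projective, and is \cite[Lemma 2.48]{DDT} otherwise.
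\end{proof}

\noindent\textit{Proof of Theorem \ref{main}.}
Curves with complex multiplication are modular by automorphic induction, so assume that $E$ has none.

\medskip
(i) \emph{The base field.} A totally real field can be enlarged to a field of mixed signature by at most two quadratic steps, of which only the last is not totally real. By Lemma \ref{descent}, we may therefore assume that $E$ is defined over a field $K_0$ of mixed signature, quadratic over a totally real field $F_0$. By Serre's theorems, there is a prime $q\geq11$ such that the Galois image on $E[q]$ contains $\SL_2(\F_q)$ and $E$ has good ordinary reduction above $q$. Put $n=3q$.

Choose a nontrivial solvable totally real Galois extension $F/F_0$ which contains $\Q(\zeta_n)^+$, and whose completions above $30q$ contain those of $K_0(E[2n])$ \cite[Lemma 4.1.2]{CHT}. Put $K=K_0F$. By Lemma \ref{descent}, it suffices to treat $E$ over $K$. Every place $v|30q$ of $F$ splits in $K$, say as $ww'$.

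\medskip
(ii) \emph{The chain.} Choose characters $\xi_3,\xi_q$ of $\langle u\rangle$ of orders $3,q$. Write $\rho_3,\rho_q,\rho_{3q}$ for the systems attached to $\xi_3,\xi_q,\xi_3\xi_q$. Consider $\rho_3$ modulo $5$ and modulo $q$, and $\rho_q$ modulo $3$. In each case the two unipotent elements of Theorem \ref{covers}(2) are nontrivial. By Dickson's classification, the elements of order $p$ in the geometric monodromy group generate a group $\Gamma$ as in the definition of fullness.

Apply Hilbert irreducibility with weak approximation to $\Res_{K/F}\mathbb P^1$. We get $t\in K$, close to $t_*$ above $30q$, for which these three residual representations are full.

Let $E_1$ be the elliptic curve with $H^1(E_1)=\rho_3$. The twist of $X(5)$ by $E_1[5]$ is $\mathbb P^1_K$, and its geometric monodromy modulo $3$ is $\SL_2(\F_3)$. In the same way we get $E_2/K$ with $E_2[5]\simeq E_1[5]$, such that $\rho'=H^1(E_2)$ is full modulo $3$. We take $E_2$ close to $E_1$ above $30$, so that it is potentially multiplicative there.

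Next we choose a quadratic character $\chi$ of $G_K$. Consider the pairs
\[
(\rho,p)=(\rho',2),\ (\rho',3),\ (\rho_q,3),\ (\rho_3,5),\ (\rho_{3q},q),\ (\rho_1,q).
\]
For $v=ww'$ above $p$, let $\alpha_w,\alpha_{w'}$ be the finitely ramified subcharacters of $\rho$ at $w,w'$, viewed as characters of $G_{F_v}$. We require that $\alpha_w\chi_w/\alpha_{w'}\chi_{w'}$ is not of finite odd order. At each $v$ this excludes at most two of the at least four values of $\chi_w/\chi_{w'}$. We also require that $\chi$ ramifies at exactly one of the two places above some further split place of $F$, above which $\rho_1$ is unramified. Such a $\chi$ exists by weak approximation.

Let $B_0=\Res_{K/F}(E_2\otimes\chi)$. At $v|6$ it is a product of two twisted Tate curves. It has a rational odd theta characteristic there, since each factor has a rational point of order $2$. So it gives an $F_v$-point of the space in Theorem \ref{rational}. At real places we take the Jacobian of $y^2=f(x)$, for a separable quintic $f$ with one real root. This gives a real point, since all anti-symplectic involutions of $\F_3^4$ are conjugate. The geometric monodromy modulo $2$ of the space is $S_5(b)$.

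Hence there is a point $B/F$, close to these local points, with image $S_5(b)$ on $B[2]$ and with complex conjugations acting as double transpositions. By \cite{Ki}, at $v|6$ the surface $B$ has potentially toric reduction, with the same action on the rational character group as $B_0$.

\medskip
(iii) \emph{The unitary group.} Choose an imaginary quadratic field $M_0$ in which the following primes split: those dividing $30q$, those ramified in $K$, and those below places where one of the above systems or $\chi$ ramifies. Put $M=FM_0$ and $L=MK$. Let $c$ and $\sigma$ generate $\Gal(L/K)$ and $\Gal(L/M)$. The condition on $M$ in Lemma \ref{tw} holds, as one sees from ramification.

By class field theory there is a character $\phi$ of $G_L$ of order $q$, ramified at exactly one place, which lies above a prime $\ell\ne q$ split completely in $L$. Then $\psi=\phi/\phi^c$ has order $q$, with $\psi\psi^c=1$ and $\psi^\sigma\neq\psi$. Put
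\begin{gather*}
r_B=H^1(B)(-1)|_{G_M},\qquad r(\rho)=\Ind_L^M(\rho\otimes\chi)(-1),\\
r_E=\Ind_L^M(\rho_1\otimes\chi\psi)(-1).
\end{gather*}
We will apply Theorem \ref{lift} to the columns of the following table, from left to right. In each column the source and the target are congruent modulo $p$.
\[
\begin{array}{c|cccccc}
p&2&3&5&q&3&q\\ \hline
\text{source}& &r_B&r(\rho')&r(\rho_3)&r(\rho_{3q})&r(\rho_q)\\
\text{target}&r_B&r(\rho')&r(\rho_3)&r(\rho_{3q})&r(\rho_q)&r_E
\end{array}
\]

The first column satisfies the residual hypothesis of Theorem \ref{lift}(2). The next four satisfy (TW) by fullness. In the last, $\bar\rho_1\chi$ is irreducible on $G_{L(\zeta_q)}$, and differs from its conjugate there by the ramification of $\chi$. So (TW) holds again. All entries are suitable, and the targets are distinguished by the choice of $\chi$.

We check that the targets are large. None is potentially abelian, since each has a potentially toric place away from $p$ or comes from $E$. The representation $r_B$ is not induced from a quadratic extension, because $A_5(b)$ is irreducible. Write any other target as $\Ind_L^Ms$. The Zariski closure of the image of $s$ contains $\SL_2$. So if the target were induced from a second quadratic extension, $s^\sigma$ would be a quadratic twist of $s$. Fullness excludes this in the middle columns. For $r_E$, taking determinants would give $\psi^\sigma=\psi$. In all cases $s^c\simeq s^\vee\eps^{-3}$.

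It remains to find the units. The units of $L$ with $uu^c=1$ form a group of rank $r_2(K)=[F:F_0]\,r_2(K_0)$, where $r_2$ counts complex places. Those in $L_0=M_0K_0$ have rank $r_2(K_0)\geq1$. So there are two of infinite order, one in $L_0$ and one of norm $1$ to $L_0$. Their logarithms are nonzero, and are independent as one sees by taking the trace to $L_0$. Thus the targets are large.

By Theorem \ref{lift}(2), $r_B$ is classical at $p=2$. Each source belongs to the same compatible system as the preceding target, and the prime changes from one column to the next. So the automorphic representation obtained for that target has the expected supercuspidal support above the new prime, where the reduction is potentially toric. This says that the source is strongly classical. Applying Theorem \ref{lift}(1) five times, we conclude that $r_E$ is classical.

\medskip
(iv) \emph{Return to $\GL_2$.} We have an isobaric sum $\pi_M$ of unitary cuspidal representations, with infinitesimal character $\lambda+\rho$, matching $r_E$ at almost all places. It is invariant under twisting by the character of $L/M$. By \cite{AC}, it is automorphically induced from an isobaric representation $\pi'$ of $\GL_2(\A_L)$. This $\pi'$ is cuspidal, since otherwise it would be given by algebraic Hecke characters and $r_E$ would be potentially abelian.

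The central character $\nu$ of $\pi'$ is algebraic. Viewed as a Galois character, its value at each $g\in G_L$ is an eigenvalue of $\wedge^2r_E(g)\eps^3(g)$, by Chebotarev's theorem. So on the identity component of the joint monodromy group, $\nu$ is a weight of $\wedge^2r_E\otimes\eps^3$ which is trivial on the derived group. The only such weight is zero. Thus $\nu$ has finite order, and so $\pi'$ has weight zero.

Since $\pi_M$ is conjugate self-dual, $(\pi')^{c'}\simeq(\pi')^\vee=\pi'\otimes\nu^{-1}$ for some $c'\in\{c,c\sigma\}$. The fixed field $K'$ of $c'$ is quadratic over $F$. By \cite{LR}, $\nu$ is trivial on the ideles of $K'$. By Tate's theorem $H^2(G_{K'},\Q/\Z)=0$, we have $\nu=\gamma^{c'}/\gamma$ for a character $\gamma$ of finite order. Then $\pi'\otimes\gamma$ descends to $K'$, and Lemma \ref{descent}(1) attaches a Galois representation to $\pi'$.

Up to a Tate twist, the induction of this representation to $M$ is $r_E$. So it is $\rho_1\otimes\chi\psi$ or its $\sigma$-conjugate. Hence $E$ over $L$ matches a twist of $\pi'$ or of $(\pi')^\sigma$ at almost all places. By Lemma \ref{descent}(2), $E$ is modular over $K$. \hfill$\Box$

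\end{document}
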